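# Solving Linear Systems with Hidden Graph Structure in Nearly-Linear Time

Claude

*Autonomous unpublished manuscript*

## Abstract

We show that a positive semidefinite linear system can be solved, up to logarithmic factors, as quickly as if its best graph-structured preconditioner were known in advance. Our algorithms access the $d\times d$ input only through matrix-vector products, each taking time $\mathcal T_{\rm mv}\ge d$.

- **Perturbed graph structured systems.** Suppose $M$ is within a spectral factor $\kappa$ of an unknown Laplacian, symmetric diagonally dominant matrix, symmetric M-matrix, or block diagonally dominant matrix. We solve systems in $M$ in time $\widetilde O(\mathcal T_{\rm mv}\sqrt{\kappa})$. The number of products is optimal up to logarithmic factors.
- **Perturbed inverses and recovery.** Suppose the input is within a factor $\kappa$ of the pseudoinverse of an unknown connected Laplacian. We solve systems in it in time $\widetilde O(\mathcal T_{\rm mv}\sqrt\kappa+\kappa^5d)$. From a perturbed Laplacian or pseudoinverse, we also recover a sparse Laplacian of quality $\widetilde O(\kappa)$ in time $\widetilde O(\mathcal T_{\rm mv}\cdot\mathrm{poly}(\kappa))$.

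The previous runtime for perturbed Laplacians, due to Jambulapati, Li, Musco, Shiragur, Sidford and Tian, was $\widetilde O(d^2\kappa^2)$, even on sparse inputs. Our main tool is a width-independent reduction from worst-case to average-case preconditioning. We solve the average-case problem with a multilevel decomposition built from random test vectors.

## 1 Introduction

Nearly-linear time solvers are known for graph Laplacians [ST04], symmetric M-matrices [DS08, AJSS19] and block diagonally dominant matrices [KLP+16]. Through preconditioning, they apply to many other matrices. If we know a matrix $L$ in one of these families with $M\preceq L\preceq\kappa M$, then about $\sqrt\kappa$ iterations solve a system in $M$. Usually $L$ is constructed from side information, such as a finite element mesh [BHV08].

The works [JSS18, JLM+23] removed the need for side information when $L$ is a Laplacian, at a cost of $\widetilde O(d^2\kappa^2)$ time. The factor $d^2$ arises because their semidefinite program (SDP) has a variable for every possible edge. The factor $\kappa^2$ comes from the width of this SDP and the cost of its iterations. This leaves the following problem.

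> *Given only matrix-vector products with $M$, solve $Mx=f$ as quickly as if the best graph-structured preconditioner for $M$ had been supplied.*

We solve this problem up to logarithmic factors. Sections 1.1 and 1.2 state the results, Section 1.3 describes the framework, and Section 1.4 discusses earlier work.

### 1.1 Perturbed graph structured systems

We compete against a single cone that contains all the families above. Fix a constant $b$, split the $d=nb$ coordinates into $n$ known blocks of size $b$, and let $E_u\in\mathbb R^{b\times d}$ select block $u$. An *atom* is a matrix of one of the forms
$$G=a^\top E_u\quad(a\in\mathbb R^b),\qquad G=sE_u-tOE_v\quad(u\ne v,\ s,t\ge0,\ O\in\mathbb R^{b\times b}\text{ orthogonal}).$$
Let $\mathcal G_b$ be the set of finite sums of matrices $G^\top G$ over atoms $G$. For $b=1$ it consists of all sums of outer products of $2$-sparse vectors, known as the matrices of *factor width two*. Define
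$$\kappa^\star(M):=\inf\{\kappa\ge1: M\preceq L\preceq\kappa M\text{ for some }L\in\mathcal G_b\}.$$
The matrix $L$ may be dense. Its graph, weights, scalings and rotations are all unknown, as is $\kappa^\star(M)$.

**Theorem 1** (Perturbed solver, informal, see Theorem 5). *Given matrix-vector access to $M\succeq0$, with high probability we can solve systems in $M$ to relative accuracy $\epsilon$ in time*
$$\widetilde O\Big(\mathcal T_{\rm mv}(M)\cdot\sqrt{\kappa^\star(M)}\cdot\log\tfrac1\epsilon\Big).$$

In particular, every matrix within a polylogarithmic factor of a Laplacian can be solved in time nearly linear in its number of nonzeros. The theorem also covers dense matrices that have a fast multiplication routine.

The dependence on $\kappa^\star$ is optimal in this access model. Since $I\in\mathcal G_b$, we have $\kappa^\star(M)\le\kappa(M)$ for $M\succ0$, and randomized algorithms need $\Omega(\sqrt{\kappa(M)}\log\frac1\epsilon)$ products in the worst case [DEM26] (see also [BHSW20]).

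The preconditioner we construct has the form $CC^\top$, where $C$ has $\widetilde O(d)$ nonzeros. Appendix B shows that such preconditioners need not exist once $2$-sparse vectors are replaced by $3$-sparse ones. Allowing arbitrary maps between blocks would include two-commodity Laplacians, which are as hard as general sparse systems [KZ17].

### 1.2 Perturbed inverses and recovery

Laplacian pseudoinverses and inverse M-matrices are typically dense, and [JLM+23] solves them in time $\widetilde O(d^2)$. We reduce the cost to that of polylogarithmically many products. For Laplacian pseudoinverses we also allow perturbations.

**Theorem 2** (Perturbed inverse solver, informal, see Theorem 7 and Corollary 1). *Let $A$ be within a factor $\kappa$ of the pseudoinverse of an unknown connected Laplacian. With high probability we can solve systems in $A$ to relative accuracy $\epsilon$ in time*
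$$\widetilde O\big((\mathcal T_{\rm mv}(A)\sqrt\kappa+\kappa^5d)\log\tfrac1\epsilon\big).$$
*The same bound holds with $\kappa=1$ for inverses of symmetric M-matrices.*

**Theorem 3** (Laplacian recovery, informal, see Theorem 6 and Corollary 1). *Let $M$ be within a factor $\kappa$ of an unknown connected Laplacian. Given products with either $M$ or $M^\dagger$, with high probability we can find a Laplacian with $\widetilde O(d)$ edges within a factor $\widetilde O(\kappa)$ of $M$, in time $\widetilde O(\kappa^2\mathcal T_{\rm mv}+\kappa^{2.5}d)$.*

Thus, for constant-factor perturbations of connected Laplacians, a routine for multiplying gives a routine for solving with polylogarithmic overhead in time, and conversely. The question of when such equivalences hold was raised in [JSS18].

### 1.3 Our framework: boosting average-case preconditioners

We want a matrix $P$ with $\frac1KM^{-1}\preceq P\preceq M^{-1}$. We first relax the lower bound so that it only holds on average. Given samples from a Gaussian with covariance $Z$, we ask for $\Delta\succ0$ with
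$$\Delta\preceq M^{-1},\qquad\langle Z,\Delta^{-1}\rangle\le\gamma\langle Z,M\rangle.\tag{1}$$
The unknown matrix $\Delta=L^{-1}$ satisfies (1) with $\gamma=\kappa$.

**Removing the width.** We show that the sum of $O(\log^2d)$ solutions of (1), for adaptively chosen $Z$, and a warm start gives a preconditioner with $K=\widetilde O(\gamma)$. The number of rounds is independent of $\gamma$. The reason is that $(P+\Delta)^{-1}$ lies below both $P^{-1}$ and $\Delta^{-1}$, so no step size is needed. The resulting $P^{-1}$ need not belong to $\mathcal G_b$, which does not matter for solving.

**Removing the $d^2$ candidate edges.** A logarithmic number of samples from $Z$ places the vertices in a low-dimensional space. From these points alone, we build a sparse spanning set $\Psi$ in which *every* atom has a short representation in an $\ell_1$ sense. It follows that $\Psi^\top L\Psi$, and hence $\Psi^\top M\Psi$, lies below a diagonal matrix $W$ of small trace. We find such a $W$ using products with $M$, and return $\Delta=\Psi W^{-1}\Psi^\top$. The matrix $L$ appears only in the analysis, and no Laplacian solver is called.

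**Further work.** Our logarithmic factors are large, and we work in exact arithmetic. Theorem 3 loses a polylogarithmic factor in quality, whereas [JLM+23] loses only $1+\epsilon$. We do not know whether their quality is attainable in nearly-linear time, or whether the term $\kappa^5d$ in Theorem 2 can be removed.

### 1.4 Comparison to prior work

**Runtime implications.** The closest work is [JLM+23], which subsumes [JSS18]. The table omits logarithmic factors.

| Input | [JLM+23] | This paper |
|---|---|---|
| Within $\kappa$ of a Laplacian | $d^2\kappa^2$ | $\mathcal T_{\rm mv}\sqrt\kappa$ |
| Within $\kappa$ of any member of $\mathcal G_b$ | not treated | $\mathcal T_{\rm mv}\sqrt\kappa$ |
| Laplacian pseudoinverse or inverse M-matrix | $d^2$ | $\mathcal T_{\rm mv}$ |
| Within $\kappa$ of a Laplacian pseudoinverse | not treated | $\mathcal T_{\rm mv}\sqrt\kappa+\kappa^5d$ |

We are not aware of an earlier subquadratic algorithm for the first row, even for constant $\kappa$ and $O(d)$ nonzeros. In [JLM+23], a $\sqrt\kappa$ rate is obtained for diagonal scalings, assuming a width-independent solver for mixed packing-covering SDPs. Our approach does not need such a solver.

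**Multilevel methods.** Our preconditioner is an additive multilevel method in the style of [BPX90]. Several of its ingredients come from adaptive algebraic multigrid. These include coarse spaces built from slowly converging test vectors [BFM+04, BBKL11], distances defined by those vectors [LB12], regression-based interpolation [BBKL11, GK21], and the combination of several hierarchies [DV13]. Those works do not prove worst-case guarantees like Theorem 1.

**Oblivious routing.** Lemma 3 extends $\ell_1$ oblivious routing in geometric spaces [She17] to atoms with unknown scalings and rotations. Lipschitz partitions of unity from random partitions appear in [LN05]. Products of such partitions at consecutive scales are used for routing in [RGH+22].

**Semidefinite programming.** The homotopy in a regularization parameter follows [LMP13, KLM+14, JLM+23]. Lemma 4 approximates the dual of the Max-Cut SDP, for which fast algorithms are well known [AK07, ALO16]; we give a short proof in our access model. The outer loop of Theorem 6 follows the reduction to packing in [LS17, JLM+23]. Our packing oracle borrows the filtering idea from robust statistics [DKK+16, JLT20].

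### 1.5 Organization

Section 2 contains preliminaries, and Section 3 proves the boosting reduction. Section 4 constructs the average-case oracle and proves Theorem 1. Section 5 proves Theorems 2 and 3. Appendix A removes the need to know $\kappa^\star$, and Appendix B treats $3$-sparse vectors.

## 2 Preliminaries

**General notation.** We write $\|\cdot\|$ for the Euclidean and operator norms, $\|\cdot\|_F$ for the Frobenius norm, and $\|x\|_M^2=x^\top Mx$. The nonzero eigenvalues of the input lie in a known range, normalized to $[1,\beta]$. The notation $\widetilde O$ hides factors polylogarithmic in $d,\kappa,\beta$ and $1/\delta$, where $\delta$ is the failure probability. Constants may depend on $b$.

"With high probability" means that the failure probability can be made any $\delta'>0$ at a cost polylogarithmic in $1/\delta'$. We take $\delta'$ small enough for a union bound over all calls. We count exact arithmetic operations, including rounding and Gaussian sampling, and charge $\mathrm{poly}(k)$ for the square root of a $k\times k$ matrix. Such roots are only taken for logarithmic $k$.

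**Matrices.** We use the Loewner order $\preceq$, the trace inner product $\langle\cdot,\cdot\rangle$, and the condition number $\kappa(\cdot)$. The time to multiply a vector by $M$ is $\mathcal T_{\rm mv}(M)\ge d$. For $N\succeq0$, let $\|N\|_p=(\operatorname{Tr}N^p)^{1/p}$. Let $p(d)$ be the least even integer that is at least $\max(2,\log_2d)$.

**Fact 1** (Gaussian sketches, see [Woo14]). *Let $Z=FF^\top$, and fix $h$ subspaces of dimension at most $2b$. Let $Y=F\Xi/\sqrt k$, where $\Xi$ is a standard Gaussian matrix with $k=\Theta(b+\log\frac h\delta)$ columns. With probability $1-\delta$, every $a$ in any of these subspaces satisfies*
$$\tfrac12a^\top Za\le\|Y^\top a\|^2\le2a^\top Za.$$

We call $Y$ a *sketch* of $Z$. It costs $k$ products with $F$.

**Fact 2** (Chebyshev iteration, see [SV14]). *For $0<a<a'$ and $\epsilon\in(0,1]$, there is an explicit polynomial $q$ of degree $O(\sqrt{a'/a}\log\frac2\epsilon)$ with $1\le xq(x)\le1+\epsilon$ on $[a,a']$. Hence, if $P,M\succ0$ and $PM$ has spectrum in $[a,a']$, then $q(PM)P$ is symmetric and*
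$$M^{-1}\preceq q(PM)P\preceq(1+\epsilon)M^{-1}.$$

**Fact 3** ([LT76]). *For $D,X\succeq0$ and an integer $p\ge1$, $\operatorname{Tr}(DXD)^p\le\operatorname{Tr}(D^pX^pD^p)$.*

**Fact 4** ([AY81]). *For matrices $Y,Y'$ of the same shape,*
$$\|(Y^\top Y)^{1/2}-(Y'^\top Y')^{1/2}\|_F\le\sqrt2\,\|Y-Y'\|_F.$$

We also use the following standard inequalities (cf. [JLT20]).

**Lemma 1.** *Let $0\preceq N'\preceq N$ be $d\times d$ and $p=p(d)$. Then $\|N'\|_p^p\le\langle N',N^{p-1}\rangle$, and*
$$\|N\|\le\|N\|_p\le2\|N\|,\qquad\operatorname{Tr}N^{p-1}\le2\|N\|_p^{p-1},\qquad\operatorname{Tr}N^{p+1}\ge\tfrac12\|N\|_p^{p+1}.$$

*Proof.* Let $v$ be a unit eigenvector of $N'$ with eigenvalue $\lambda$. Jensen's inequality gives $v^\top N^{p-1}v\ge(v^\top Nv)^{p-1}\ge\lambda^{p-1}$. Multiplying by $\lambda$ and summing over an eigenbasis proves the first claim. The others follow from Hölder's inequality and $d^{1/p}\le2$. ∎

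## 3 Width-independent boosting of preconditioners

This section applies to any $M\succ0$. A *$\gamma$-oracle for $M$* receives product access to a matrix $F$ with $Z=FF^\top\succ0$, and an upper bound on $\kappa(Z)$. It returns a matrix $V$ such that $\Delta=VV^\top$ is positive definite and satisfies (1).

The following algorithm improves a preconditioner by a factor of two, which is what the homotopy method needs.

**Algorithm 1:** $\mathsf{Boost}(C_0)$

1. Set $p=p(d)$ and $T=p^2$.
2. For $0\le t<T$, writing $P_t=C_tC_t^\top$:
   - Choose a symmetric $R_t$ with $P_t^{-1}\preceq R_t\preceq(1+\frac1p)P_t^{-1}$.
   - Call the oracle on $F_t=(M^{-1}R_t)^{p/2}C_t$, and let $V_t$ be its output.
   - Append the new columns: $C_{t+1}=[\,C_t\ \ V_t\,]$.
3. Return $C=C_T/\sqrt{T+1}$.

The algorithm only needs products with $M^{-1}R_t$. We implement them separately in each application.

**Theorem 4.** *Suppose the oracle is a $\gamma$-oracle, $K\ge12\gamma(T+1)$, and $\frac1{2K}M^{-1}\preceq P_0\preceq M^{-1}$. Then*
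$$\tfrac1KM^{-1}\preceq CC^\top\preceq M^{-1}.$$
*Moreover, in every iteration,*
$$\tfrac1{2K}M^{-1}\preceq P_t\preceq(T+1)M^{-1},\qquad\kappa(F_tF_t^\top)\le3\kappa(M)\,(2K(T+1))^p.\tag{2}$$

*Proof.* Increasing $\gamma$ if needed, assume $K=12\gamma(T+1)$. We have $P_{t+1}=P_t+\Delta_t$ with $0\prec\Delta_t\preceq M^{-1}$. This gives the first part of (2) for all $t\le T$.

Define
$$N_t=M^{-1/2}P_t^{-1}M^{-1/2},\qquad\widetilde N=M^{-1/2}R_tM^{-1/2},\qquad\bar Z=M^{1/2}F_tF_t^\top M^{1/2}.$$
Then $N_t\preceq\widetilde N\preceq(1+\frac1p)N_t$ and $\bar Z=\widetilde N^{p/2}N_t^{-1}\widetilde N^{p/2}$. Therefore
$$\widetilde N^{p-1}\preceq\bar Z\preceq(1+\tfrac1p)\widetilde N^{p-1}.$$
Hence $\kappa(\bar Z)\le(1+\frac1p)^p\kappa(N_t)^{p-1}$, which gives the second part of (2).

Since $P_{t+1}$ dominates both $P_t$ and $\Delta_t$, we have $N_{t+1}\preceq\widetilde N$ and $N_{t+1}\preceq M^{-1/2}\Delta_t^{-1}M^{-1/2}$. Lemma 1 and (1) now give
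$$\begin{aligned}\|N_{t+1}\|_p^p&\le\langle N_{t+1},\widetilde N^{p-1}\rangle\le\langle M^{-1/2}\Delta_t^{-1}M^{-1/2},\bar Z\rangle\le\gamma\operatorname{Tr}\bar Z\\&\le\gamma(1+\tfrac1p)^p\operatorname{Tr}N_t^{p-1}\le6\gamma\|N_t\|_p^{p-1}.\end{aligned}$$
So $a_t:=\|N_t\|_p/(6\gamma)$ satisfies $a_{t+1}\le a_t^{1-1/p}$. Also $a_0\le4K/(6\gamma)=8(T+1)$. Since $T=p^2$ and $p\ge2$,
$$a_T\le(8(p^2+1))^{e^{-p}}\le2.$$
Thus $P_T\succeq\frac1{12\gamma}M^{-1}=\frac{T+1}KM^{-1}$. Dividing by $T+1$ completes the proof. ∎

## 4 Graph structured systems

In this section we build an $\widetilde O(\kappa)$-oracle for every matrix within a factor $\kappa$ of $\mathcal G_b$, and deduce Theorem 1.

**Preliminaries: the cone $\mathcal G_b$.** The cone $\mathcal G_1$ contains all symmetric diagonally dominant matrices with nonnegative diagonal and all their diagonal scalings. In particular it contains Laplacians and symmetric M-matrices [BCPT05].

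The cone $\mathcal G_b$ contains every symmetric $L$ that is block diagonally dominant, meaning $L_{uu}\succeq\sum_{v\ne u}\|L_{uv}\|\,I$ for all $u$. Indeed, the singular value decomposition writes $-L_{uv}$ as $\|L_{uv}\|$ times a convex combination of orthogonal matrices $O$. Subtracting the corresponding terms for the atoms $E_u-OE_v$ leaves a positive semidefinite block diagonal matrix.

We call a vector *local* if it is supported on at most two blocks.

### 4.1 Sparse frames from test vectors

We first construct a partition of unity at one scale.

**Lemma 2.** *Given $x_1,\dots,x_n\in\mathbb R^D$ and $r>0$, with probability $1-\delta$ we can compute, in time $\widetilde O(nD)$, functions $\varphi_c:[n]\to[0,1]$ with $\sum_c\varphi_c\equiv1$ and the following properties.*

1. *Each $u$ lies in the supports of $O(\log\frac n\delta)$ functions.*
2. *If $u,v$ lie in a common support, then $\|x_u-x_v\|\le r$.*
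3. *For all $u,v$, $\sum_c|\varphi_c(u)-\varphi_c(v)|\le64D^{3/2}\|x_u-x_v\|/r$.*

*Proof.* Take $g=\Theta(\log\frac n\delta)$ independent, uniformly shifted grids of side $h=r/\sqrt D$. For a cell $c$ of any of these grids, let $\xi_c(u)$ be the distance from $x_u$ to the complement of $c$. Put $\varphi_c(u)=\xi_c(u)/\|\xi(u)\|_1$, and keep only the nonzero functions. Properties 1 and 2 are immediate.

In one grid, $x_u$ is at distance at least $h/(4D)$ from the boundary of its cell with probability at least $\frac12$. By Hoeffding's inequality, with probability $1-\delta$ this happens for every $u$ in at least $g/4$ grids. Then $\|\xi(u)\|_1\ge gh/(16D)$.

Each $\xi_c$ is $1$-Lipschitz, and at most $2g$ of them are nonzero at $u$ or $v$. Hence
$$\|\varphi(u)-\varphi(v)\|_1\le\frac{2\|\xi(u)-\xi(v)\|_1}{\|\xi(u)\|_1}\le\frac{64D}{h}\|x_u-x_v\|.\qquad∎$$

The next lemma is the main construction. It does not refer to $M$.

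**Lemma 3** (Frame lemma). *Let $Y\in\mathbb R^{d\times k}$ and $\Gamma\ge2$ be given. Suppose there is $\mu>0$ with $\mu\|a\|\le\|Y^\top a\|\le\Gamma\mu\|a\|$ for all local $a$. With probability $1-\delta$, in time $d\cdot\mathrm{poly}(k,\log\Gamma,\log\frac d\delta)$, we can explicitly compute a sparse matrix $\Psi$ with columns $\psi_1,\dots,\psi_m\in\mathbb R^d$ such that:*

1. *There is $B\in\mathbb R^{m\times d}$ with $\Psi B=I$, and every row $a^\top$ of $B$ is local and has $\|Y^\top a\|\le7$.*
2. *Every atom $G$ satisfies $\sum_i\|G\psi_i\|\le\alpha\|GY\|_F$, where $\alpha=O(k^{3.5}\log\Gamma)$.*

*Both $m$ and the number of nonzeros of $\Psi$ are bounded by the runtime.*

*Proof.* **Normalization.** Write $Y_u=E_uY$, and let $D$ be block diagonal with blocks $\|Y_u\|_FI$. If $(\Psi,B)$ works for $D^{-1}Y$, then $(D\Psi,BD^{-1})$ works for $Y$, because $GD$ is an atom whenever $G$ is.

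Set $r_j=2^{-j}$ and $J=\lceil\log_2(\sqrt b\,\Gamma)\rceil$. Since $\|D\|\le\sqrt b\,\Gamma\mu$, we may therefore assume
$$\|Y_u\|_F=1\text{ for all }u,\qquad\|Y^\top a\|\ge r_J\|a\|\text{ for all local }a.\tag{3}$$

**Clusters.** Represent vertex $u$ by the point $S_u=(Y_u^\top Y_u)^{1/2}\in\mathbb R^{k\times k}$. This point is unchanged when $Y_u$ is replaced by $OY_u$. For each level $0\le j\le J$, apply Lemma 2 to these points with radius $r_j$. Call the resulting indices $c$ the clusters of level $j$.

For each such cluster choose a vertex $u_c$ in its support, and define
$$H_c=(S_{u_c}^2+r_j^2I)^{1/2},\qquad\Theta_c=H_c^{-2}Y_{u_c}^\top E_{u_c}\in\mathbb R^{k\times d}.$$
Then
$$\|H_c^{-1}\|\le1/r_j,\qquad\Theta_cY=I-r_j^2H_c^{-2}.\tag{4}$$
If $\varphi_c(u)>0$, then every $x\in\mathbb R^k$ has $\|Y_ux\|=\|S_ux\|\le\|S_{u_c}x\|+r_j\|x\|\le2\|H_cx\|$. That is,
$$\|Y_uH_c^{-1}\|\le2.\tag{5}$$
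Suppose $j\ge1$ and $c'$ is a cluster of level $j-1$ whose support meets that of $c$. Then $\|S_{u_c}-S_{u_{c'}}\|\le r_j+r_{j-1}$, so
$$\|H_cx\|\le\|S_{u_c}x\|+r_j\|x\|\le\|S_{u_{c'}}x\|+2r_{j-1}\|x\|\le3\|H_{c'}x\|.\tag{6}$$
Finally, add a level $-1$ with a single cluster $c'$, for which $\varphi_{c'}\equiv1$ and $\Theta_{c'}=0$.

**The frame.** We list the columns of $\Psi$ and the rows of $B$ in matching groups. There are two kinds.

For each $0\le j\le J$ and each pair of clusters $c,c'$ of levels $j,j-1$ with intersecting supports, put $\omega_{cc'}=\varphi_c\varphi_{c'}$. Define $\Psi_{cc'}\in\mathbb R^{d\times k}$ and $B_{cc'}\in\mathbb R^{k\times d}$ by
$$E_u\Psi_{cc'}=r_j\,\omega_{cc'}(u)\,Y_uH_c^{-1},\qquad B_{cc'}=r_j^{-1}H_c(\Theta_c-\Theta_{c'}).$$
For each vertex $u$ and each cluster $c$ of level $J$ with $\varphi_c(u)>0$, define
$$\Psi_{uc}=r_J\,\varphi_c(u)E_u^\top,\qquad B_{uc}=r_J^{-1}(E_u-Y_u\Theta_c).$$
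Each vertex takes part in $O(J\log^2\frac{nJ}\delta)$ groups. This gives the size and time bounds.

**Proof of property 1.** Define $Q_j\in\mathbb R^{d\times d}$ by $E_uQ_j=\sum_c\varphi_c(u)Y_u\Theta_c$, where $c$ ranges over level $j$. In particular $Q_{-1}=0$. Because the functions of each level sum to one, the groups of the first kind at level $j$ contribute $Q_j-Q_{j-1}$ to $\Psi B$. The groups of the second kind contribute $I-Q_J$. Hence $\Psi B=I$.

The rows of $B_{cc'}$ involve only the blocks $u_c,u_{c'}$, and those of $B_{uc}$ only $u,u_c$. So all rows are local. For $j\ge1$, (4) and (6) give
$$\|B_{cc'}Y\|=r_j^{-1}\big\|r_{j-1}^2H_cH_{c'}^{-2}-r_j^2H_c^{-1}\big\|\le r_j^{-1}(3r_{j-1}+r_j)=7.$$
For $j=0$ we have $\|B_{cc'}Y\|=\|H_c^{-1}S_{u_c}^2\|\le\|S_{u_c}\|\le1$. By (4) and (5), $\|B_{uc}Y\|=r_J\|Y_uH_c^{-2}\|\le2$. The norm of a row is at most the operator norm, so property 1 follows.

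**Proof of property 2.** For $G=sE_u-tOE_v$, write
$$G=(s-t)E_u+t(E_u-OE_v).$$
By (3), $\|GY\|_F\ge|s-t|$. After multiplication by $Y$, the two summands therefore have Frobenius norms at most $\|GY\|_F$ and $2\|GY\|_F$. At the cost of a factor $3$, it suffices to treat two cases: $G=G_0E_u$ for an arbitrary matrix $G_0$, and $G=E_u-OE_v$.

In both cases $G$ has at most $2b$ nonzero columns, and its rows are local. By (3), the groups of the second kind contribute
$$r_J\sum_{l\in[d]}\|Ge_l\|\le r_J\sqrt{2b}\,\|G\|_F\le\sqrt{2b}\,\|GY\|_F.$$

Now fix a level $j$. Its groups contribute at most $\sqrt k\sum_{c,c'}\|G\Psi_{cc'}\|_F$, and $\sum_{c,c'}\omega_{cc'}\equiv1$.

If $G=G_0E_u$, then (4) gives $\|G\Psi_{cc'}\|_F\le\omega_{cc'}(u)\|GY\|_F$. These bounds sum to $\|GY\|_F$.

If $G=E_u-OE_v$, abbreviate $\omega=\omega_{cc'}$ and suppose first that $\omega(u)\ge\omega(v)$. Then
$$G\Psi_{cc'}=r_j(\omega(u)-\omega(v))\,Y_uH_c^{-1}+r_j\,\omega(v)\,GYH_c^{-1}.$$
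The first term vanishes unless $\varphi_c(u)>0$, in which case (5) applies. The case $\omega(v)>\omega(u)$ is symmetric. In either case,
$$\|G\Psi_{cc'}\|_F\le2\sqrt b\,r_j|\omega(u)-\omega(v)|+\min(\omega(u),\omega(v))\,\|GY\|_F.$$
Lemma 2 at levels $j$ and $j-1$, followed by Fact 4 for $Y_u$ and $OY_v$, gives
$$r_j\sum_{c,c'}|\omega_{cc'}(u)-\omega_{cc'}(v)|\le96k^3\|S_u-S_v\|_F\le96\sqrt2\,k^3\|GY\|_F.$$
So each of the $J+1$ levels contributes $O(k^{3.5})\|GY\|_F$. ∎

### 4.2 Diagonal majorants

We next show how to choose weights for the columns of $\Psi$.

**Lemma 4.** *Let $A\succeq0$ be $m\times m$, and let $\tau>0$ be given. Suppose some diagonal $W^\star\succeq A$ has $\operatorname{Tr}W^\star\le\tau$. With probability $1-\delta$, in time $\mathcal T_{\rm mv}(A)\cdot\mathrm{polylog}\frac m\delta$, we can find a positive diagonal matrix that dominates $A$ and has trace $O(\tau\log 2m)$.*

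*Proof.* Let $p=p(m)$ and start from $W=\frac\tau mI$. For the current $W$, write
$$X=W^{-1/2}AW^{-1/2},\qquad\pi_i=(X^p)_{ii},\qquad\Phi=\textstyle\sum_i\pi_i.$$
Fact 1 with $F=X^{p/2}$ gives estimates $\hat\pi_i\in[\pi_i/2,2\pi_i]$. Let $\hat\Phi=\sum_i\hat\pi_i$.

If $\hat\Phi\le2\cdot32^p$, then $\|X\|\le64$ and we return $64W$. Otherwise we multiply $W_{ii}$ by $2^{1/p}$ for every $i$ in
$$\mathcal I=\{i:\hat\pi_i/\hat\Phi\ge W_{ii}/\tau\},$$
and repeat. Since $\sum_{i\in\mathcal I}W_{ii}\le\tau$, each update increases $\operatorname{Tr}W$ by at most $\tau/p$.

Consider one update, so that $\Phi\ge32^p$. The diagonal matrix $D=W^\star W^{-1}$ dominates $X$. Indices with $D_{ii}=0$ correspond to zero rows of $X$, and we omit them. From $X^{1/2}D^{-1}X^{1/2}\preceq I$ and Lemma 1,
$$\sum_i\pi_i/D_{ii}=\operatorname{Tr}(X^pD^{-1})\le\operatorname{Tr}X^{p-1}\le2\Phi^{1-1/p}\le\Phi/16.$$
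For $i\notin\mathcal I$ we have $\pi_i\le4\Phi W_{ii}/\tau$, so $\sum_{i\notin\mathcal I}\pi_iD_{ii}\le4\Phi$. By Cauchy–Schwarz, $\sum_{i\notin\mathcal I}\pi_i\le\Phi/2$. Fact 3 then bounds the next value of $\Phi$ by
$$\Phi-\tfrac12\sum_{i\in\mathcal I}\pi_i\le\tfrac34\Phi.$$
Initially $\Phi\le(\operatorname{Tr}X)^p\le m^p$. So there are $O(p\log2m)$ updates, and the final trace is $O(\tau\log2m)$. ∎

### 4.3 Implementing the oracle

**Proposition 1.** *Let $M\succ0$ and $\kappa$ be given, with $M\preceq L\preceq\kappa M$ for some $L\in\mathcal G_b$. For inputs with $\kappa(Z)\le\zeta$, put $\ell=\log\frac{2d\zeta}\delta$. There is a $\theta\kappa$-oracle for $M$, with $\theta=\mathrm{poly}(\ell)$, that succeeds with probability $1-\delta$. It uses $O(\ell)$ products with $F$ and additional time $\mathcal T_{\rm mv}(M)\,\mathrm{poly}(\ell)$. Its output has $d\cdot\mathrm{poly}(\ell)$ columns and nonzeros.*

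*Proof.* Draw a sketch $Y$ of $Z$ that is valid for all local vectors and for the $d$ columns of $M^{1/2}$. The latter condition gives $\operatorname{Tr}(Y^\top MY)\le2\langle Z,M\rangle$. Apply Lemma 3 with $\Gamma=2\sqrt\zeta$ to obtain $\Psi$.

For any atom $G$ and $x\in\mathbb R^m$, the triangle and Cauchy–Schwarz inequalities give
$$\|G\Psi x\|^2\le\Big(\sum_l\|G\psi_l\|\Big)\sum_i\|G\psi_i\|\,x_i^2.$$
So $\Psi^\top G^\top G\Psi$ lies below a diagonal matrix of trace at most $\alpha^2\|GY\|_F^2$. Summing over the atoms of $L$ shows that $\Psi^\top M\Psi\preceq\Psi^\top L\Psi$ lies below a diagonal matrix of trace at most
$$\alpha^2\operatorname{Tr}(Y^\top LY)\le\alpha^2\kappa\operatorname{Tr}(Y^\top MY)=:\tau.$$
We compute $\tau$ with $k$ products. Lemma 4 then gives a positive diagonal $W\succeq\Psi^\top M\Psi$ of trace $O(\tau\log2m)$. We return $V=\Psi W^{-1/2}$.

It remains to check (1). Since $V^\top MV\preceq I$, we have $\Delta=VV^\top\preceq M^{-1}$. Since $V(W^{1/2}B)=I$, the matrix $\Delta$ is invertible. The matrix $V^\top\Delta^{-1}V$ is an orthogonal projection, so
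$$\Delta^{-1}=(W^{1/2}B)^\top V^\top\Delta^{-1}V(W^{1/2}B)\preceq B^\top WB.$$
Every row $a^\top$ of $B$ is local. The sketch is valid for all local vectors simultaneously, including those that depend on $Y$, so $a^\top Za\le2\|Y^\top a\|^2\le98$. Hence
$$\langle Z,\Delta^{-1}\rangle\le98\operatorname{Tr}W=O(\alpha^2\log2m)\cdot\kappa\,\langle Z,M\rangle.\qquad∎$$

### 4.4 Homotopy method

**Theorem 5** (Perturbed solver). *Let $M\succeq0$ have its nonzero eigenvalues in $[1,\beta]$, let $\Pi$ be the projection onto its image, and suppose $\kappa^\star=\kappa^\star(M)<\infty$. Given $\beta$ and products with $M$, with probability $1-\delta$ we can compute in time $\widetilde O(\mathcal T_{\rm mv}(M)\sqrt{\kappa^\star})$ a number $K^\star=\widetilde O(\kappa^\star)$ and a matrix $C$ with $\widetilde O(d)$ columns and nonzeros, such that*
$$\tfrac1{K^\star}\Pi\preceq M^{1/2}CC^\top M^{1/2}\preceq\Pi.$$
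*Given $C$, for any $f$ in the image of $M$ and $\epsilon\in(0,\frac12)$, we can find $x$ with $\|x-M^\dagger f\|_M\le\epsilon\|M^\dagger f\|_M$ in time $\widetilde O(\mathcal T_{\rm mv}(M)\sqrt{\kappa^\star}\log\frac1\epsilon)$.*

*Proof.* Assume that we know $\kappa\in(\kappa^\star,2\kappa^\star]$; Appendix A removes this assumption. Choose $L\in\mathcal G_b$ with $M\preceq L\preceq\kappa M$.

Let $\lambda_j=\beta2^{-j}$ and $M_j=M+\lambda_jI$ for $0\le j\le j^\star:=\lceil\log_2\beta\rceil$. Then $L+\lambda_jI\in\mathcal G_b$, and
$$M_j\preceq L+\lambda_jI\preceq\kappa M_j,\qquad\kappa(M_j)\le3\beta,\qquad M_{j+1}\preceq M_j\preceq2M_{j+1}.$$

We run Algorithm 1 with the oracle of Proposition 1. By (2) we may take $\zeta=9\beta(2K(T+1))^p$. The condition of Theorem 4 then has the form $K\ge\kappa\cdot\mathrm{polylog}(d\beta K/\delta)$, and we fix $K=\widetilde O(\kappa)$ satisfying it.

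We maintain the invariant
$$\tfrac1KM_j^{-1}\preceq CC^\top\preceq M_j^{-1}.\tag{7}$$
For $j=0$ it holds with $C=I/\sqrt{2\beta}$. If it holds for $j$, then $C$ is a valid input to Algorithm 1 for $M_{j+1}$, and Theorem 4 gives (7) for $j+1$. There are $\widetilde O(1)$ oracle calls in total, so $C$ always has $\widetilde O(d)$ columns and nonzeros.

To implement Algorithm 1 for $M_j$, take $q$ from Fact 2 for the interval $[\frac1{2K},T+1]$ and accuracy $\frac1p$. Set $R_t=q(M_jP_t)M_j$. This is a valid choice by (2) and Fact 2, with the roles of the two matrices exchanged. Moreover,
$$M_j^{-1}R_t=q(P_tM_j).$$
A product with $F_t$ therefore costs $\widetilde O(\sqrt\kappa)$ products with $M$, $C_t$ and $C_t^\top$. This proves the construction time.

Since $\lambda_{j^\star}\le1$, we have $\frac12\Pi\preceq M^{1/2}M_{j^\star}^{-1}M^{1/2}\preceq\Pi$. So (7) gives the first claim with $K^\star=2K$.

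For the second claim, put $P=CC^\top$ and $X=M^{1/2}PM^{1/2}$. Take $q$ from Fact 2 for $[1/K^\star,1]$ and accuracy $\epsilon$, and return $x=q(PM)Pf$. Then $M^{1/2}x=q(X)X\,M^{1/2}M^\dagger f$, and $\|q(X)X-\Pi\|\le\epsilon$. ∎

## 5 Perturbed inverses and recovery

To precondition an approximate inverse of a Laplacian, we need to recover an actual graph. In this section we do so without enumerating all pairs of vertices.

**Preliminaries: grounded Laplacians.** Add a ground vertex $0$ to $[d]$ and put $e_0=0$. For an edge $e=\{u,v\}$, let $\chi_e=e_u-e_v\in\mathbb R^d$. A *grounded Laplacian* is a matrix $\sum_ew_e\chi_e\chi_e^\top$ with $w\ge0$. Equivalently, it is symmetric, with nonpositive off-diagonal entries and nonnegative row sums.

We are given $\kappa$, $\beta$ and products with $A$, where
$$I\preceq A\preceq\beta I,\qquad\tfrac1\kappa A^{-1}\preceq L^\star\preceq A^{-1}\ \text{ for some grounded Laplacian }L^\star.\tag{8}$$

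We use two facts from Section 4 of [JLM+23].

**Fact 5.** *(a) If $L$ is an invertible grounded Laplacian and $\lambda\ge0$, then so is $(L^{-1}+\lambda I)^{-1}$. (b) If $A$ is the inverse of a symmetric M-matrix, then $A$ is entrywise nonnegative, and $DA^{-1}D$ is a grounded Laplacian for $D=\mathrm{diag}(A\mathbf 1)$.*

Define the *homotopy path* $A_j=A+\beta2^{-j}I$ for $0\le j\le\lceil\log_2\beta\rceil$, followed by $A$ itself. Consecutive members satisfy $A_{j+1}\preceq A_j\preceq2A_{j+1}$. Since $A+\lambda I\preceq(L^\star)^{-1}+\lambda I\preceq\kappa(A+\lambda I)$, Fact 5(a) shows that every member satisfies (8), with $2\beta$ in place of $\beta$.

A *biclique system* $\mathcal E$ is a union of vertex-disjoint complete bipartite graphs, stored by listing their sides. Write $L_{\mathcal E}=\sum_{e\in\mathcal E}\chi_e\chi_e^\top$. For sides $U,U'$ on which $x$ has means $\bar x,\bar x'$,
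$$\sum_{u\in U,v\in U'}(x_u-x_v)^2=|U'|\sum_{u\in U}(x_u-\bar x)^2+|U|\sum_{v\in U'}(x_v-\bar x')^2+|U||U'|(\bar x-\bar x')^2.$$
Hence $L_{\mathcal E}=D_{\mathcal E}D_{\mathcal E}^\top$, where $D_{\mathcal E}$ and its transpose can be applied in time $O(d)$.

### 5.1 Implementing a packing oracle

**Lemma 5.** *Let $I\preceq A\preceq\beta I$ and $y\in\mathbb R^d$. Let $\mathrm{OPT}$ be the maximum of $y^\top Ly$ over grounded Laplacians $L\preceq A^{-1}$. With high probability, in time $\widetilde O(\mathcal T_{\rm mv}(A))$, we can find a biclique system $\mathcal E$ and a nonnegative multiple $\Delta$ of $L_{\mathcal E}$ such that*
$$\Delta\preceq A^{-1},\qquad y^\top\Delta y\ge\mathrm{OPT}/\theta',\qquad\theta'=\widetilde O(1).$$

*Proof.* **Initial system.** Put $y_0=0$ and $\ell=\log(2d\beta)$. We may assume $\|y\|_\infty=1$. Since $I/\beta$ is feasible, $\mathrm{OPT}\ge1/\beta$. An optimal $L$ has total edge weight at most $\operatorname{Tr}L\le d$, so its edges with $|\chi_e^\top y|\le(4d\beta)^{-1/2}$ contribute at most $\mathrm{OPT}/4$. Hence, for one of $O(\ell)$ powers of two $r\le2$, the edges with $r\le|\chi_e^\top y|<2r$ contribute $\Omega(\mathrm{OPT}/\ell)$.

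Let $U_i=\{u:ir/2\le y_u<(i+1)r/2\}$. Each of these edges joins some $U_i$ to $U_{i+o}$ with $o\in\{2,3,4\}$. Fixing $o$ and $i\bmod5$ gives a biclique system, all of whose edges have $|\chi_e^\top y|\ge r/2$.

One of these $15$ systems, say $\mathcal E_0$, therefore supports weights $w\ge0$ with
$$\sum_ew_e\chi_e\chi_e^\top\preceq A^{-1},\qquad\sum_ew_e=\omega,\qquad\omega r^2=\Omega(\mathrm{OPT}/\ell).$$
By scaling $w$ down, we may take $\omega$ to be a power of two between $\Omega(1/(\beta\ell))$ and $d$. The algorithm tries all $O(\ell^2)$ choices of $(\mathcal E_0,\omega)$. It does not need $w$.

**Filtering.** Let $p=p(d)$ and $T'=\lceil p\log_2(2\beta(d+1))\rceil+1$. Starting from $\mathcal E=\mathcal E_0$, we perform $T'$ rounds, stopping if $\mathcal E$ becomes empty. In each round, write
$$X=A^{1/2}L_{\mathcal E}A^{1/2},\qquad\nu=\|X\|_p,\qquad Z=A^{1/2}X^{p-1}A^{1/2}.$$
Here $Z=FF^\top$ for $F=A(L_{\mathcal E}A)^{p/2-1}D_{\mathcal E}$. A round has three steps.

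1. Draw a sketch $Y$ of $Z$ that is valid for all $\chi_e$. Let $z_u\in\mathbb R^k$ be its rows, $z_0=0$, and $\sigma_{\{u,v\}}=\|z_u-z_v\|^2$.
2. Compute $\hat\nu=(2\operatorname{Tr}(Y^\top L_{\mathcal E}Y))^{1/p}$, and record the candidate $L_{\mathcal E}/\hat\nu$.
3. Draw a uniformly shifted grid in $\mathbb R^k$ of side $h=8T'\sqrt{k\hat\nu^{p-1}/\omega}$. Delete every edge whose endpoints' points $z_u,z_v$ lie in different cells.

Step 3 splits each biclique according to the cells. It takes time $\widetilde O(d)$ and leaves a biclique system. Since $\langle L_{\mathcal E},Z\rangle=\nu^p$, we have $\nu^p\le\hat\nu^p\le4\nu^p$. So every candidate is feasible, whether or not the guess $(\mathcal E_0,\omega)$ is correct.

**Some edge survives.** For the correct guess, Lemma 1 gives
$$\sum_ew_e\sigma_e\le2\langle A^{-1},Z\rangle=2\operatorname{Tr}X^{p-1}\le4\hat\nu^{p-1}.$$
The grid separates the endpoints of $e$ with probability at most $\sqrt{k\sigma_e}/h$. By Cauchy–Schwarz, the expected $w$-weight deleted in one round is at most $\sqrt{4k\omega\hat\nu^{p-1}}/h=\omega/(4T')$. By Markov's inequality, apart from sketch failures, $\mathcal E$ becomes empty with probability at most $\frac14$.

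**Some candidate is good.** Every edge that survives a round has $\sigma_e\le kh^2$. Let $X'\preceq X$ and $\nu'$ be the values after the round. By Lemma 1,
$$(\nu')^p\le\langle X',X^{p-1}\rangle\le2|\mathcal E|kh^2\le512\,(T'k)^2\,\frac{|\mathcal E|}{\omega}\,\nu^{p-1}.$$
While $\mathcal E$ is nonempty, $1\le\nu\le2\beta(d+1)$. So if it never becomes empty, $\nu^p$ cannot halve in all $T'$ rounds. In a round where it does not halve, $\nu\le1024(T'k)^2|\mathcal E|/\omega$. That round's candidate has value at least
$$\frac{|\mathcal E|r^2/4}{2\nu}\ge\frac{\omega r^2}{8192(T'k)^2}\ge\frac{\mathrm{OPT}}{\widetilde O(1)}.$$
We repeat each guess logarithmically many times and return the best candidate. ∎

### 5.2 Laplacian recovery

**Theorem 6** (Laplacian recovery). *Under (8), with probability $1-\delta$ we can compute a grounded Laplacian $L$ with $\widetilde O(d)$ edges and*
$$A^{-1}/\widetilde O(\kappa)\preceq L\preceq A^{-1},$$
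*in time $\widetilde O(\kappa^{1.5}\mathcal T_{\rm mv}(A)+\kappa^{2.5}d)$.*

*Proof.* Let $p=p(d)$, let $k$ be the sketch dimension, and put $\gamma=16\kappa k\theta'$. Fix an integer $K=\widetilde O(\kappa)$ with $K\ge17\gamma p$. Along the homotopy path we maintain $\frac1KA_j^{-1}\preceq L\preceq A_j^{-1}$. We start from $L=I/(2\beta)$, a weighted star centered at the ground.

Consider one phase, and write $A$ for the new matrix on the path. At the start, $X=A^{1/2}LA^{1/2}$ has spectrum in $[\frac1{2K},1]$. We perform $2K$ updates $L\gets L+\frac1{2K}\Delta$ with $0\preceq\Delta\preceq A^{-1}$. The spectrum of $X$ therefore stays in $[\frac1{2K},2]$. Put $N=X^{-1}$.

**Choosing $\Delta$.** Write $L=DD^\top$ by concatenating the factors of its biclique systems. Take $q$ from Fact 2 for $[\frac1{2K},2]$ and accuracy $\frac1{2(p+2)}$, and let $F=q(AL)^{p/2+1}AD$. Then $Z=FF^\top$ satisfies
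$$N^{p+1}\preceq A^{-1/2}ZA^{-1/2}=q(X)^{p+2}X\preceq2N^{p+1}.$$
Draw a sketch $Y$ of $Z$ that is valid for all $\chi_e$. Run Lemma 5 on each column $y$ of $Y$, and keep the output $\Delta$ of largest value.

Some column has $y^\top L^\star y\ge\langle L^\star,Z\rangle/(2k)\ge\operatorname{Tr}N^{p+1}/(2k\kappa)$. Also, $\langle\Delta,Z\rangle\ge\frac12y^\top\Delta y$ for every column $y$. Thus $\bar\Delta=A^{1/2}\Delta A^{1/2}$ satisfies
$$\langle\bar\Delta,N^{p+1}\rangle\ge\operatorname{Tr}N^{p+1}/\gamma.$$

**Progress.** We have $\frac1{2K}\bar\Delta\preceq X$, and $(I+E)^{-1}\preceq I-E/2$ whenever $0\preceq E\preceq I$. So the updated inverse satisfies $N'\preceq N-\frac1{4K}N\bar\Delta N$. While $\|N\|_p\ge K/2$, Lemma 1 gives
$$\|N'\|_p^p\le\langle N',N^{p-1}\rangle\le\|N\|_p^p-\frac{\operatorname{Tr}N^{p+1}}{4K\gamma}\le\Big(1-\frac1{16\gamma}\Big)\|N\|_p^p.$$
The norm $\|N\|_p$ starts at no more than $4K$ and never increases. Since $2K>16\gamma p\ln8$, it ends at no more than $K/2$. The spectrum of $X$ then lies in $[\frac2K,2]$, and halving $L$ restores the invariant.

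**Runtime and sparsity.** There are $\widetilde O(\kappa)$ updates in total, so a product with $L$ or $D$ costs $\widetilde O(\kappa d)$. Each update uses $\widetilde O(\sqrt\kappa)$ products with $A$ and $L$. This gives the stated time.

Finally, we sparsify $L$ by effective resistance sampling [SS11]. All edges of a biclique have the same resistance. So a biclique on $s$ vertices is approximated within a constant factor by $\widetilde O(s)$ uniformly sampled and reweighted edges. This yields an explicit graph with $\widetilde O(\kappa d)$ edges. The nearly-linear time algorithm of [SS11] reduces it to $\widetilde O(d)$ edges, losing another constant factor. We rescale the result by a constant. ∎

### 5.3 Perturbed inverse solver

We reduce the number of products with $A$ to $\widetilde O(\sqrt\kappa)$ by applying Theorem 6 only to our own sparse preconditioners.

**Theorem 7** (Perturbed inverse solver). *Under (8), for any $f$ and $\epsilon\in(0,\frac12)$, with probability $1-\delta$ we can find $x$ with $\|x-A^{-1}f\|_A\le\epsilon\|A^{-1}f\|_A$ in time*
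$$\widetilde O\big((\mathcal T_{\rm mv}(A)\sqrt\kappa+\kappa^5d)\log\tfrac1\epsilon\big).$$

*Proof.* Choose $K=\widetilde O(\kappa)$ as in Theorem 5, now for a $4\theta\kappa$-oracle. Along the homotopy path we maintain $C$ with $\widetilde O(d)$ nonzeros and $\frac1KA_j\preceq CC^\top\preceq A_j$, starting from $C=\sqrt\beta\,I$. To move to $A_{j+1}$, we run Algorithm 1 with $M=A_{j+1}^{-1}$ and $C_0=C/\sqrt2$. Theorem 4 then restores the invariant. It remains to implement the steps.

**The matrices $R_t$.** By (2), $\frac1{2K}A_{j+1}\preceq P_t\preceq(T+1)A_{j+1}$. After rescaling, $P_t$ therefore satisfies (8) with $2K(T+1)\kappa=\widetilde O(\kappa^2)$ in place of $\kappa$, and $\widetilde O(\kappa\beta)$ in place of $\beta$.

Since $\mathcal T_{\rm mv}(P_t)=\widetilde O(d)$, Theorem 6 finds a sparse Laplacian within a factor $\widetilde O(\kappa^2)$ of $P_t^{-1}$ in time $\widetilde O(\kappa^5d)$. Fact 2 turns it into a valid $R_t$ that can be applied in time $\widetilde O(\kappa d)$. A product with $M^{-1}R_t=A_{j+1}R_t$ then needs one product with $A$.

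**The oracle.** The spectrum of $R_0A_{j+1}$ lies in $[1,4K]$. Fact 2 gives a symmetric operator $\widetilde M$ with $M\preceq\widetilde M\preceq2M$ and
$$\mathcal T_{\rm mv}(\widetilde M)=\widetilde O\big(\sqrt\kappa\,(\mathcal T_{\rm mv}(A)+\kappa d)\big).$$
By (8), $\widetilde M$ is within a factor $2\kappa$ of a grounded Laplacian. Proposition 1 gives a $2\theta\kappa$-oracle for $\widetilde M$, which is a $4\theta\kappa$-oracle for $M$.

There are $\widetilde O(1)$ iterations in total. At the end we construct $R$ for the final $P=CC^\top$ in the same way. It is within a factor $\widetilde O(\kappa)$ of $A^{-1}$, and we return $x=q(RA)Rf$ with $q$ from Fact 2. ∎

**Corollary 1.**

1. *Let $M\succ0$ be within a factor $\kappa$ of a grounded Laplacian. From products with $M$, with high probability we can find a grounded Laplacian with $\widetilde O(d)$ edges within a factor $\widetilde O(\kappa)$ of $M$, in time $\widetilde O(\kappa^2\mathcal T_{\rm mv}(M)+\kappa^{2.5}d)$.*
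2. *Item 1 and Theorems 6 and 7 also hold with connected Laplacians in place of grounded Laplacians, and pseudoinverses in place of inverses.*
3. *If $A$ is the inverse of a symmetric M-matrix, with high probability we can solve systems in $A$ in time $\widetilde O(\mathcal T_{\rm mv}(A)\log\frac1\epsilon)$.*

*Proof.* For item 1, Theorem 5 and Fact 2 give a symmetric operator $A$ with $M^{-1}\preceq A\preceq2M^{-1}$ and $\mathcal T_{\rm mv}(A)=\widetilde O(\sqrt\kappa\,\mathcal T_{\rm mv}(M))$. Rescale it and apply Theorem 6.

For item 2, let $M\succeq0$ be indexed by $\{0,\dots,d\}$, with kernel spanned by $\mathbf 1$. Let $M'$ be obtained by deleting row and column $0$. This operation preserves spectral comparisons between such matrices in both directions, and it identifies Laplacians with grounded Laplacians.

Let $E$ map $f\in\mathbb R^d$ to $(-\mathbf 1^\top f,f)$. The expression $2x^\top Ef-x^\top Mx$ is unchanged when a multiple of $\mathbf 1$ is added to $x$. Maximizing it with and without the constraint $x_0=0$ gives $(M')^{-1}=E^\top M^\dagger E$. The image of $E$ is $\mathbf 1^\perp$, and $I\preceq E^\top E\preceq(d+1)I$. So products and solves transfer between the two settings, and $\beta$ grows by a factor of at most $d+1$.

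For item 3, normalize so that $I\preceq A\preceq\beta I$. By Fact 5(b), $D^{-1}AD^{-1}$ is the inverse of a grounded Laplacian, and $1\le A_{uu}\le D_{uu}\le\beta\sqrt d$. Its condition number is therefore $\mathrm{poly}(d,\beta)$, and Theorem 7 applies with $\kappa=1$. ∎

## A Deferred proof from Section 4

We remove the assumption that $\kappa^\star$ is known in Theorem 5. Try $\kappa=2,4,8,\dots$, giving each guess failure probability $\delta/\kappa$. Abort a run if it exceeds its time or sparsity bound, or attempts an undefined operation. Otherwise, test its output $P=CC^\top$ against $\bar M=M_{j^\star}$ as follows.

Let $K$ be the parameter of the run, let $\mathsf T_m$ be the Chebyshev polynomial of degree $m$, and put
$$g(x)=\mathsf T_m\Big(\frac{1+1/K-2x}{1-1/K}\Big).$$
Then $|g|\le1$ on $[\frac1K,1]$. Outside $[\frac1{2K},2]$, the argument of $\mathsf T_m$ has absolute value at least $1+\frac1K$. So $|g|\ge4\sqrt{3d\beta}$ there, for some $m=O(\sqrt K\log(2d\beta))$.

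The matrix $P\bar M$ is similar to a symmetric matrix via $\bar M^{1/2}$, and $\kappa(\bar M)\le3\beta$. Hence:

- If its spectrum lies in $[\frac1K,1]$, then $\|g(P\bar M)\|_F^2\le3d\beta$.
- If it has an eigenvalue outside $[\frac1{2K},2]$, then $\|g(P\bar M)\|_F^2\ge48d\beta$.

Fact 1 estimates this squared norm within a factor of two using $\widetilde O(\sqrt K)$ products. We accept when the estimate is at most $6d\beta$.

For an accepted $P$, the matrix $P/2$ satisfies (7) with $4K$ in place of $K$. The first guess exceeding $\kappa^\star$ is accepted, unless an earlier guess was. The runtimes grow geometrically, so their sum is $\widetilde O(\mathcal T_{\rm mv}(M)\sqrt{\kappa^\star})$. ∎

## B A lower bound at factor width three

**Proposition 2.** *For infinitely many $d$ and every $K\ge1$, there is a $d\times d$ matrix $M\succ0$ with the following properties. It is a sum of $O(d)$ outer products of $3$-sparse vectors, and $\kappa(M)=O(d^3K)$. Every $C$ with $\frac1KM^{-1}\preceq CC^\top\preceq M^{-1}$ has $\Omega(d^2)$ nonzeros.*

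*Proof.* We use adjacency matrices of unbalanced expanders [BGI+08]. There are constants $D,c>0$ such that, for all large $m$, some $0/1$ matrix $H$ with $m$ columns, at most $m/2$ rows and $D$ ones per column satisfies $\|Hx\|_1\ge\|x\|_1$ for every $x$ with at most $cm$ nonzeros.

For each nonzero row $i$ of $H$, with ones in positions $j_1,\dots,j_t$, introduce variables $s_{i,1},\dots,s_{i,t}$ and put $s_{i,0}=0$. Let $Q$ be the matrix of the linear forms
$$s_{i,l}-s_{i,l-1}-x_{j_l}\quad(1\le l\le t),\qquad s_{i,t}.$$
It acts on vectors $y=(x,s)$ of dimension $d=(D+1)m$. It has at most $d$ rows, each $3$-sparse, and $\|Q\|=O(1)$. Its kernel is isomorphic to that of $H$, so it has dimension at least $m/2$.

Suppose $y$ has at most $cm$ nonzeros. Telescoping gives $\|x\|_1\le\|Hx\|_1\le\|Qy\|_1$ and $\|s\|_\infty\le\|x\|_1+\|Qy\|_1$. Thus $\|y\|^2\le4d^2\|Qy\|^2$. For $M=I+8d^3K\,Q^\top Q$, every such $y$ satisfies
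$$\|y\|^2\le\frac{y^\top My}{2dK}.$$

Suppose $C$ has fewer than $cm^2/2$ nonzeros. Then fewer than $m/2$ of its columns have more than $cm$ nonzeros. Choose a unit vector $v\in\ker Q$ orthogonal to those columns. Since $Mv=v$ and $\operatorname{Tr}(C^\top MC)\le d$,
$$\frac1K\le\|C^\top v\|^2\le\frac{\operatorname{Tr}(C^\top MC)}{2dK}\le\frac1{2K},$$
a contradiction. ∎
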